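\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{\bf Zero dissipation limit of full compressible Navier--Stokes equations with shock waves of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We prove that every viscous shock wave of the one-dimensional full compressible Navier--Stokes equations for an ideal polytropic gas is spectrally and nonlinearly stable, whatever its strength. The assumptions are $1<\gamma\le5/3$ and an explicit upper bound on the ratio of heat conductivity to viscosity. They hold for monatomic gases, for air, and for every Prandtl number at least $3/4$. For strong shocks this stability had been observed numerically. As a consequence, every piecewise smooth Euler flow with non-interacting shocks, and every Riemann solution without vacuum, is a zero dissipation limit of Navier--Stokes solutions with well-prepared data. No wave is assumed to be small.

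\section{Introduction}

The one-dimensional motion of a viscous, heat-conducting gas is governed, in Lagrangian coordinates, by
\begin{equation}\label{NS}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+p_x=\ve\Big(\frac{u_x}{v}\Big)_x,\\
&\Big(e+\frac{u^2}2\Big)_t+(pu)_x=\kappa\Big(\frac{\theta_x}{v}\Big)_x+\ve\Big(\frac{uu_x}{v}\Big)_x .
\end{aligned}\right.
\end{equation}
Here $v>0$ is the specific volume, $u$ the velocity and $\theta>0$ the temperature. The viscosity $\ve$ and the conductivity $\kappa$ are positive constants. The gas is ideal and polytropic:
\[
p=\frac{R\theta}{v}=\frac{\G e}{v},\qquad \G=\gamma-1>0 .
\]
We keep the ratio $\nu=\G\kappa/(R\ve)$ fixed. With $U=(v,u,e+u^2/2)$, system \eqref{NS} takes the form $U_t+F(U)_x=\ve(B(U)U_x)_x$. Its formal limit as $\ve\to0$ is the Euler system
\begin{equation}\label{Euler}
U_t+F(U)_x=0,\qquad F(U)=(-u,p,pu),
\end{equation}
with characteristic speeds $\lambda_1=-\sqrt{\gamma p/v}$, $\lambda_2=0$, $\lambda_3=\sqrt{\gamma p/v}$.

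A basic question is whether solutions of \eqref{Euler} that contain shocks are limits of solutions of \eqref{NS}. For artificial viscosity, the corresponding question was answered by Goodman--Xin \cite{GX} for weak non-interacting shocks and by Bianchini--Bressan \cite{BB} for small total variation. For the isentropic Navier--Stokes equations, see Hoff--Liu \cite{HL}, Chen--Perepelitsa \cite{CP} and Chen--Kang--Vasseur \cite{CKV}.

For the full system, Jiang--Ni--Sun \cite{JNS} treated rarefaction waves, Ma \cite{M} contact discontinuities, Wang \cite{W} shocks, and Huang--Wang--Yang \cite{HWY,HWY1} certain superpositions. Huang--Jiang--Wang \cite{HJW} proved the limit from Riemann data for two weak rarefaction waves and a weak contact discontinuity, and Huang--Wang \cite{HW} studied shock data. The large-time behavior of generic weak Riemann solutions was determined by Kang--Vasseur--Wang \cite{KVW}. In these works on the full system, the shocks are weak.

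What has been missing for strong shocks is the stability of the shock layer. Gilbarg \cite{Gi} constructed this layer for every strength in 1951. Kawashima--Matsumura \cite{KM} proved its stability under a smallness condition, by the anti-derivative method of \cite{MN,Go}. For strong shocks, both nonlinear stability (Mascia--Zumbrun \cite{MZ1,MZ2}) and the inviscid limit (Rousset \cite{Rou} for artificial viscosity, Gu\`es--M\'etivier--Williams--Zumbrun \cite{GMWZ} for physical viscosity) are known \emph{under a spectral hypothesis} on the layer. This hypothesis does not follow from convexity of the entropy \cite{BFZ}. For the ideal gas, Humpherys--Lyng--Zumbrun \cite{HLZ} checked it numerically over a wide range of parameters, but to our knowledge it has not been proved. For barotropic gases, shocks of any strength can be handled by means of an effective velocity; see Vasseur--Yao \cite{VY}, He--Huang \cite{HH} and, for large perturbations, Mei--Yuan \cite{MY}.

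In this paper we prove the spectral hypothesis for all shocks of \eqref{NS}, provided that
\begin{equation}\label{H}
1<\gamma\le\frac53,\qquad 0<\nu\le\nu_*:=\frac{3\gamma-1}{2}.
\end{equation}
Without bulk viscosity one has $\nu=3\gamma/(4\,\mathrm{Pr})$, where $\mathrm{Pr}$ is the Prandtl number, and bulk viscosity only lowers $\nu$. The bound on $\nu$ therefore holds whenever $\mathrm{Pr}\ge3/4$. It holds for monatomic gases ($\gamma=5/3$, $\mathrm{Pr}=2/3$, $\nu=15/8$) and for air ($\gamma=7/5$, $\mathrm{Pr}\approx0.71$). It also holds for Eucken's value $\mathrm{Pr}=4\gamma/(9\gamma-5)$, for all $\gamma\in(1,5/3]$.

By a \emph{shock} we mean states $U_-\ne U_+$ with $v_\pm,\theta_\pm>0$ and a speed $\sigma$ that satisfy the Rankine--Hugoniot relations and Lax's inequalities for the first or the third family. Its \emph{viscous shock wave} is the solution $\bar U((x-\sigma t)/\ve)$ of \eqref{NS} with $\bar U(\pm\infty)=U_\pm$. Our main results are the following.

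\begin{theorem}\label{th1}
Assume \eqref{H}, let $\ve=1$, and let $\bar U$ be a viscous shock wave of any strength.
\begin{itemize}
\item[(i)] The linearization of \eqref{NS} about $\bar U$, in the frame of the wave, has no eigenvalue $\lambda\neq0$ with $\mathrm{Re}\,\lambda\ge0$.
\item[(ii)] If $U(0)=\bar U+\partial_xZ_0$ and $\|Z_0\|_{H^2}$ is small enough, then the solution of \eqref{NS} is global and $\sup_x|U(t,x)-\bar U(x-\sigma t)|\to0$ as $t\to\infty$.
\item[(iii)] If $E_0=\|U(0)-\bar U\|_{L^1\cap H^4}$ is small enough, then the solution is global, and for a suitable shift $d(t)$,
\[
\|U(t)-\bar U(\cdot-\sigma t-d(t))\|_{L^r}\le CE_0(1+t)^{-\frac12(1-\frac1r)},\qquad 2\le r\le\infty .
\]
\end{itemize}
\end{theorem}

We call a weak solution $U^0$ of \eqref{Euler} on $[0,T]\times\mathbb R$ \emph{piecewise smooth} if there are smooth curves $\chi_1(t)<\dots<\chi_n(t)$, $n\ge0$, with the following properties. In each complementary region $U^0$ is $C^\infty$ up to the boundary. Across each curve it has a shock for every $t\in[0,T]$. It is constant for large $x$ and for large $-x$, and $v,\theta$ have positive lower bounds.

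\begin{theorem}\label{th2}
Assume \eqref{H}, and let $U^0$ be a piecewise smooth solution with shocks of any strength. For all small $\ve$, system \eqref{NS} has a smooth solution $U^\ve$ on $[0,T]\times\mathbb R$ such that
\[
|U^\ve-U^0|(t,x)\le C\ve^{\frac12}+C\sum_{j=1}^n e^{-c|x-\chi_j(t)|/\ve},
\qquad \sup_{0\le t\le T}\|(U^\ve-U^0)(t)\|_{L^2}\le C\ve^{\frac12}.
\]
\end{theorem}

\begin{theorem}\label{th3}
Assume \eqref{H}, and let $U^R(x/t)$ be any Riemann solution of \eqref{Euler} without vacuum. It may contain shocks, rarefaction waves and a contact discontinuity of any strength. For small $\ve$ there are smooth solutions $U^\ve$ of \eqref{NS} on $[0,T_\ve]\times\mathbb R$, with $T_\ve\to\infty$ and with values in a fixed compact subset of $\{v>0,\theta>0\}$, such that
\[
\lim_{\ve\to0}\ \sup_{(t,x)\in\Sigma_h,\ t\le T_\ve}|U^\ve-U^R|(t,x)=0\qquad\text{for all }h>0 .
\]
Here $\Sigma_h$ is the set of points of $\{t\ge0\}$ at distance at least $h$ from the origin and from the lines of discontinuity of $U^R$.
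\end{theorem}

\begin{remark}
The data in Theorems \ref{th2} and \ref{th3} are well prepared, as in \cite{GX,W,HWY,HWY1}. We do not treat the discontinuous Riemann data themselves, as \cite{HJW} does for weak waves. For a strong shock that would require stability under large perturbations. The range \eqref{H} is what our estimate gives, and we do not claim that it is optimal.
\end{remark}

The new ingredient is an energy for the anti-derivatives $(\Phi,\Psi,W)$ of the perturbation. Let $\Pi=p-u_x/v$ be the total stress of the layer and let $q=\nu e_x/v$. We use the unknowns
\[
z=\Psi/\Pi,\qquad \Theta=W-u\Psi+qz .
\]
This amounts to comparing two flows when a particle has received the same impulse $\int\Pi\,dt$, rather than at the same time. The ratio $q/\Pi=\nu e_x/(\G e-u_x)$ does not contain $v$, and for this reason the volume perturbation drops out of the equation for $\Theta$. With an explicit weight for $\Theta$, the dissipation becomes a pointwise positive quadratic form.

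At the two ends of the layer our energy is of the type used in \cite{KM}. The use of the impulse as a time variable is the classical reciprocal transformation of gas dynamics \cite{Ro}. Division by the reference pressure plays a related role in the barotropic work \cite{MY}. The asymptotic expansion in Section 2.2 follows \cite{GX}.

\medskip
\noindent{\bf Notations.} $\|\cdot\|$ and $\|\cdot\|_j$ are the norms of $L^2(\mathbb R)$ and $H^j(\mathbb R)$. A prime on a profile is the derivative in the travelling variable $\xi$, and $[\cdot]$ is the jump across a shock. The positive constants $c,C$ may depend on the Euler solution but not on $\ve$.

\section{Approximate profiles}

In the variables $\tau=t/\ve$, $y=x/\ve$, system \eqref{NS} becomes
\begin{equation}\label{NS1}
U_\tau+\cF(U)_y=0,\qquad \cF(U)=F(U)-B(U)U_y=(-u,\ \Pi,\ \Pi u-q),
\end{equation}
where
\begin{equation}\label{Piq}
v\Pi=\G e-u_y,\qquad vq=\nu e_y .
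\end{equation}
The linearization of $\cF$ at a given function $U$ is $V\mapsto\cA V-\cB V_y$, with
\[
\cA V=DF(U)V-(DB(U)V)U_y,\qquad \cB=B(U).
\]

\subsection{Viscous shock wave}

By Gilbarg's theorem \cite{Gi}, every shock has a viscous shock wave, unique up to translation, and $v,\theta$ are strictly monotone along it. System \eqref{NS1} is invariant under $(y,u)\mapsto(-y,-u)$ and under
\begin{equation}\label{sym}
(v,u,e)(\tau,y)\longmapsto(l_1v,\ l_2u,\ l_2^2e)(l_2^2\tau/l_1,\ l_2y),\qquad l_1,l_2>0 .
\end{equation}
The latter multiplies the speed $\sigma$ by $l_2/l_1$ and the constant $\Pi+\sigma^2v$ by $l_2^2/l_1$. We may therefore normalize the wave so that
\begin{equation}\label{norm}
\sigma=-1,\qquad \xi=y+\tau,\qquad \Pi+v=1 .
\end{equation}
In this subsection and in Section 3.2, the letters $v,u,e,p,\Pi,q$ refer to this wave. Put $m=\Pi'$. The profile equations are
\begin{equation}\label{prof}
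v'=u'=-m,\qquad m=v\Pi-\G e,\qquad \nu e'=vq,\qquad q'=e'-m\Pi .
\end{equation}
Differentiating, we obtain
\begin{equation}\label{prof2}
m'+\G e'=m(v-\Pi),\qquad \nu e''=vq'-mq .
\end{equation}
By monotonicity $m,q\ge0$. They cannot vanish together, since the orbit is not an equilibrium. If only one of them vanished at a point, its derivative would be negative there. Hence $m,q>0$, and $p_-<\Pi<p_+$.

Set
\[
s=\frac2{\gamma+1},\qquad k=1-s,\qquad\text{so that}\qquad \G s=2k,\quad \gamma s>1,\quad \frac34\le s<1 .
\]
By \eqref{prof}, $e-q-\Pi^2/2$ is constant. Hence $m+\G q$ equals $\Pi-\Pi^2/s$ minus a constant. This quadratic vanishes at $p_\pm$, so $p_-+p_+=s$ and the constant is $p_-p_+/s$. We introduce the positive functions
\[
\alpha=\frac\Pi s,\qquad \beta=\frac{p_-p_+}{s\Pi},\qquad r=\frac m\Pi,\qquad a=\frac{\G q}{\Pi},\qquad \rho=\frac qm,\qquad g=\frac{e'}m=\frac{v\rho}\nu .
\]
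In these terms
\begin{equation}\label{simplex}
G:=1-\alpha-\beta=r+a=(1+\G\rho)r>0,\qquad v=1-s\alpha,\qquad \G(e-q)=s\alpha(k\alpha+\beta).
\end{equation}
The profile is not explicit in general. The following bounds will be enough.

\begin{lemma}\label{lem-prof}
The function $\rho$ takes its values between $1$ and $\rho_*=(\nu-1)/\G$. If $\nu\le1$, then moreover
\[
g\le s,\qquad (1-\nu)g\le\frac s2(1+\alpha).
\]
\end{lemma}

\begin{proof}
From \eqref{prof} and \eqref{prof2},
\[
\rho'=\frac{\G v}\nu\rho(\rho-\rho_*)+\Pi(\rho-1).
\]
If $\rho>\max(1,\rho_*)$ at some point, then $\rho$ blows up at a finite $\xi$. If $\rho<\min(1,\rho_*)$ at some point, then $\rho$ reaches zero at a finite $\xi$. Both contradict $m,q>0$.

Let $\nu\le1$. Then $\rho\le1$, that is, $v/\nu\ge g$. Since $p=\Pi-m/v$,
\[
g'=\frac v\nu(g-\Pi)-vg+pg+\G g^2 .
\]
Where $g>s$ we have $g>\Pi$, and so $g'\ge g(\gamma g-1)$. As $\gamma s>1$, this would force blow-up. Thus $g\le s$.

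The function $\hat g=(1-\nu)g$ satisfies
\[
\hat g'=\frac{(1-\nu)v}{\nu}(\hat g-\Pi)+p\hat g+\G g\hat g .
\]
Where $\hat g\ge(s+\Pi)/2$, this gives
\[
\hat g'\ge\hat g(\gamma\hat g-\Pi)\ge\Pi\Big(\frac\gamma2(s-\Pi)+\G\Pi\Big)\ge\frac m2+\G p_-^2,
\]
because $m\le\Pi(s-\Pi)/s\le\gamma\Pi(s-\Pi)$. So if $\hat g-(s+\Pi)/2$ were nonnegative at one point, it would tend to $+\infty$. This contradicts $g\le s$.
\end{proof}

We record two standard facts. First, \eqref{prof} is a planar system for $(\Pi,e)$, and its Jacobian matrix at an end state is
\[
\begin{pmatrix}v-p&-\G\\-vp/\nu&v/\nu\end{pmatrix},\qquad\text{with determinant}\quad \frac v\nu(v-\gamma p)=\frac v\nu\Big(1-\frac{2p}s\Big).
\]
As $p_-<s/2<p_+$, the state $U_-$ is a repeller and $U_+$ is a saddle. The connection is therefore transversal. Fix its translation by $v(0)=(v_-+v_+)/2$. It then depends smoothly on the shock, and $\bar U-U_\pm$ decays exponentially as $\xi\to\pm\infty$, with all derivatives in $\xi$ and in the parameters.

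Second, $\mathbf l_1=dp-\lambda_3\,du$ is a left eigenvector of $DF$ for $\lambda_1$. The jump relations give $[v]=[u]=-[p]$ and $[e+u^2/2]-u_+[u]=p_-[p]$. Hence
\[
\mathbf l_1(U_+)[U]=[p]\Big(\frac{\G p_-+p_+}{v_+}+\lambda_3(U_+)\Big)>0 .
\]
With the right eigenvectors $\mathbf r_i$, this is the Liu--Majda condition
\begin{equation}\label{LM}
\det\big([U],\mathbf r_2(U_+),\mathbf r_3(U_+)\big)\ne0 .
\end{equation}

\subsection{Approximation of a piecewise smooth flow}

Let $U^0$ be as in Theorem \ref{th2}. We write the argument for one shock curve $\chi$; see Remark \ref{several} for the general case. Let $U_\pm(t)$ be the traces of $U^0$ on the curve, and let $\bar U(t,\xi)$ be the viscous shock wave joining them.

\begin{lemma}\label{lem-app}
There is a smooth function $d(t)$ and, for small $\ve$, there are smooth functions $U^a,\cR$ with
\begin{equation}\label{appeq}
U^a_\tau+\cF(U^a)_y=\cR_y,\qquad \|\cR(\tau,\cdot)\|_{H^2(dy)}\le C\ve^{3/2}\quad(0\le\tau\le T/\ve).
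\end{equation}
With $\xi=(x-\chi(t))/\ve-d(t)$, they satisfy
\begin{equation}\label{appest}
\begin{gathered}
|U^a-U^0|\le Ce^{-c|\xi|}+C\ve\mathbf 1_{|x|\le C},\qquad |U^a-\bar U|\le C\ve(1+|\xi|),\\
|U^a_y-\bar U_\xi|+|U^a_{yy}-\bar U_{\xi\xi}|+|U^a_\tau+\dot\chi\bar U_\xi|\le C\ve .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing function $H^+$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, and put $H^-=1-H^+$. For a function that is smooth up to the curve on each side, a superscript $\pm$ denotes a smooth extension of its restriction to $\pm(x-\chi)>0$. We take
\[
U^a=\sum_\pm H^\pm(\xi)\,(U^0+\ve U^1)^\pm(t,x)+P_0(t,\xi)+\ve P_1(t,\xi),
\qquad P_0=\bar U-\sum_\pm H^\pm U_\pm(t).
\]
Here $P_1$ will decay exponentially in $\xi$, and off the curve $U^1$ will solve
\begin{equation}\label{outer}
U^1_t+(DF(U^0)U^1)_x=(B(U^0)U^0_x)_x .
\end{equation}

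Let $Q=U^a_t+F(U^a)_x-\ve(B(U^a)U^a_x)_x$, and let $Q^\pm$ be the same expression for $(U^0+\ve U^1)^\pm$. On their own side the extensions satisfy \eqref{Euler} and \eqref{outer}. On the other side the errors vanish to infinite order at the curve. Hence $H^\pm Q^\pm=O(\ve^2)$. After the substitution $x=\chi+\ve(\xi+d)$, the difference
\[
\mathcal E=\ve\Big(Q-\sum_\pm H^\pm Q^\pm\Big)
\]
is a smooth function of $(t,\xi,\ve)$, and it decays exponentially in $\xi$ with all derivatives. It vanishes at $\ve=0$ by the profile equation.

Put $\cL V=(\cA-\dot\chi)V-\cB V_\xi$, with coefficients evaluated at $\bar U$. Then $\partial_\ve\mathcal E|_{\ve=0}=(\cL P_1)_\xi+f$, where
\[
f=\bar U_t-\dot d\,\bar U_\xi+\partial_\xi\cL\Big(\sum_\pm H^\pm\big\{(U^1)^\pm+(\xi+d)(U^0_x)^\pm\big\}\big|_{x=\chi(t)}\Big).
\]
Since $U^0$ solves \eqref{Euler}, $f$ decays exponentially. The condition $\int f\,d\xi=0$ reads
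\begin{equation}\label{trans}
\big[(DF(U^0)-\dot\chi)(U^1+d\,U^0_x)\big]-\dot d\,[U^0]=f_0(t),
\end{equation}
where the smooth function $f_0$ depends only on $U^0$.

By \eqref{LM}, or its mirror image for a 3-shock, \eqref{trans} determines $\dot d$ and the two outgoing characteristic components of $U^1$ from $d$ and the incoming ones. The linear problem \eqref{outer}, \eqref{trans} is thus solved by integration along characteristics \cite{LY}. To meet the compatibility conditions, extend the coefficients and the sources smoothly to slightly earlier times, with sources that vanish near the new initial time, and start from zero. This gives a smooth $d$ and a compactly supported $U^1$ that is smooth up to the curve.

Next we solve $\cL P_1=-\int_{-\infty}^\xi f$, whose right-hand side decays exponentially at both ends. The first row is algebraic and gives the volume component. The other two rows form an inhomogeneous variational equation of the planar profile system. The exponential dichotomy at the saddle gives a solution that decays at that end and depends smoothly on $t$. At the node every solution decays.

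Now $\mathcal E=O(\ve^2e^{-c|\xi|})$, so that
\[
|Q|+|\ve Q_x|\le C\ve e^{-c|\xi|}+C\ve^2\mathbf 1_{|x|\le C}.
\]
In particular $\int Q\,dx=O(\ve^2)$. We subtract $\varphi(x)\int_0^t\!\int Q\,dx\,dt'$ from $U^a$, where $\varphi\in C_c^\infty$ has integral one and is supported away from the curve. The new residual obeys the same bound and has integral zero. Its primitive $\cR=\int_{-\infty}^xQ\,dx'$ satisfies
\[
|\cR|+|\cR_y|+|\cR_{yy}|\le C\ve^2\big(\mathbf 1_{|x|\le C}+e^{-c|\xi|}\big),
\]
which gives \eqref{appeq}. The bounds \eqref{appest} follow from the formula for $U^a$.
\end{proof}

\subsection{Superposition of shocks, rarefaction waves and a contact discontinuity}

Let $U^R$ be a Riemann solution without vacuum, with constant states $U_-,U_*,U^*,U_+$ from left to right. For $\delta>0$ we define a nearby exact solution $U^{R,\delta}$ of \eqref{Euler}.

For $|x|\le\delta$, let $u=u_*$, $p=p_*$ and $v=v_*+(v^*-v_*)H^+(x/\delta)$. For $x\ge\delta$, if the 3-wave is a shock, translate it by $2\delta$. Otherwise take the simple wave on the same rarefaction curve whose speed $w=\lambda_3$ solves
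\[
w_t+ww_x=0,\qquad w(0,x)=\lambda_3(U^*)+\big(\lambda_3(U_+)-\lambda_3(U^*)\big)H^+(x/\delta-2).
\]
This $w$ is smooth, and it lies between the translates of the centered wave by $\delta$ and by $3\delta$. The 1-wave is treated symmetrically in $x\le-\delta$.

Since $\lambda_1<0<\lambda_3$, the three pieces never meet. Hence $U^{R,\delta}$ is a piecewise smooth solution for all $t\ge0$. Its range and its shock states do not depend on $\delta$, and
\begin{equation}\label{Rdelta}
\lim_{\delta\to0}\ \sup_{\Sigma_h}|U^{R,\delta}-U^R|=0\qquad\text{for all }h>0 .
\end{equation}

\section{Proof of the main results}

\subsection{Reformulation of the problem}

Let $U^a$ solve the equation in \eqref{appeq}. A viscous shock wave is the case $\cR=0$. We look for a solution $U=U^a+Z_y$ of \eqref{NS1} with
\begin{equation}\label{P}
Z_\tau+\cF(U^a+Z_y)-\cF(U^a)=-\cR .
\end{equation}
The linearized equation is $Z_\tau+\cA Z_y-\cB Z_{yy}=0$, with coefficients evaluated at $U^a$. For a symmetric matrix field $\cS(\tau,y)$, its solutions satisfy $\frac12\frac d{d\tau}\int Z\cdot\cS Z\,dy=-\cD[Z]$, where
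\begin{equation}\label{D}
\cD[Z]=\int\Big\{\cS Z\cdot(\cA Z_y-\cB Z_{yy})-\frac12Z\cdot\cS_\tau Z\Big\}dy .
\end{equation}

For a state $U$ and a vector $V$, let $\pi_UV=(V_2,V_3-uV_2)$. These are the variations of $u$ and $e$ in the direction $V$. Define the matrix $\cS_0(U)$ by
\[
V\cdot\cS_0(U)V=V_1^2+\frac vpV_2^2+\frac\G{p^2}(V_3-uV_2)^2 .
\]
A direct computation shows that
\begin{equation}\label{S0}
\cS_0\,DF\ \text{ is symmetric},\qquad V\cdot\cS_0BV=\frac{V_2^2}p+\frac{\nu\G}{vp^2}(V_3-uV_2)^2 .
\end{equation}
The next proposition is the main step of the paper.

\begin{proposition}[Weighted energy estimate]\label{prop-key}
Assume \eqref{H}. For every viscous shock wave $\bar U(\xi)$, $\xi=y-\sigma\tau$, there is a uniformly positive definite matrix $\bar\cS(\xi)$ such that the form \eqref{D} built from $\bar U$ and $\bar\cS$ satisfies
\begin{equation}\label{key}
\bar\cD[Z]\ge c\,\|\pi_{\bar U}Z_y\|^2\qquad\text{for all }Z\in H^2 .
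\end{equation}
The matrix $\bar\cS$ is smooth in $\xi$ and in the shock, and $\bar\cS-\cS_0(\bar U)$ decays exponentially with all derivatives. The constants are uniform on compact sets of shocks.
\end{proposition}

\begin{proposition}[Nonlinear estimate]\label{prop-nl}
Let $U^a$ solve the equation in \eqref{appeq} for $0\le\tau\le T/\ve$, with values in a fixed compact subset of $\{v>0,\theta>0\}$. Let $\Pi^a$ be its total stress \eqref{Piq}. Suppose that, for some $\cS$ and some $c_0,C_0>0$,
\begin{gather}
|U^a_\tau|+|U^a_y|+|U^a_{yy}|\le C_0,\quad \|\cR\|_2\le C_0\ve^{\frac32},\quad c_0\le\cS\le C_0,\quad \Pi^a+\frac{v^a_\tau}{2v^a}\ge c_0,\label{hyp1}\\
\cD[Z]\ge c_0\|\pi_{U^a}Z_y\|^2-C_0\ve\|Z\|^2-C_0\ve^{\frac12}\|Z_y\|^2\qquad\text{for all }Z\in H^2 .\label{hyp2}
\end{gather}
If $\ve$ and $\|Z(0)\|_2$ are small enough, then \eqref{P} has a solution on $[0,T/\ve]$, and
\[
\sup_\tau\|Z(\tau)\|_2^2+\int_0^{T/\ve}\|Z_y\|_1^2\,d\tau\le C\big(\|Z(0)\|_2^2+\ve\big).
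\]
The statement remains true for $\ve=0$, with $T/\ve=\infty$.
\end{proposition}

These propositions are proved in Sections 3.2 and 3.3. We first deduce the theorems.

\begin{proof}[Proof of Theorem \ref{th1}]
(i) The eigenvalue equation is $\lambda V=-(\cL V)'$, with $\cL V=(\cA-\sigma)V-\cB V'$. Let $V\in H^1$ be a solution, with $\lambda\ne0$ and $\mathrm{Re}\,\lambda\ge0$. Then $Z=-\cL V/\lambda$ lies in $H^2$, $Z'=V$, and $e^{\lambda\tau}Z(\xi)$ solves the linearization of \eqref{P}. Therefore
\[
\mathrm{Re}\,\lambda\int\overline{Z}\cdot\bar\cS Z\,d\xi+\bar\cD[\mathrm{Re}\,Z]+\bar\cD[\mathrm{Im}\,Z]=0 .
\]
By \eqref{key}, $\pi_{\bar U}V=0$. The momentum equation then reduces to $(\Pi V_1/v)'=0$, and so $V=0$.

(ii) Along the wave, $\Pi+v_\tau/(2v)=p-u_y/(2v)\ge p$. So Proposition \ref{prop-nl} applies with $U^a=\bar U$, $\cS=\bar\cS$ and its parameter $\ve$ equal to $0$. By \eqref{P}, $|\frac d{d\tau}\|Z_y\|^2|\le C\|Z_y\|_1^2$. Thus $\|Z_y\|^2$ and its derivative are integrable in time. Hence $\|Z_y\|\to0$, and $\|Z_y\|_{L^\infty}^2\le2\|Z_y\|\|Z_{yy}\|\to0$.

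(iii) We use the theorem of Mascia--Zumbrun \cite{MZ1,MZ2}, whose structural hypotheses hold for \eqref{NS}; see also \cite{HLZ}. It gives conclusion (iii) for any Lax shock profile with three properties: the eigenvalue equation has no nontrivial exponentially decaying solution for $\mathrm{Re}\,\lambda\ge0$, $\lambda\ne0$; the connection is transversal; and the Liu--Majda condition holds. The first is part (i). The other two were checked in Section 2.1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $U^a$ from Lemma \ref{lem-app}, and let $\bar\cS(t,\xi)$ be given by Proposition \ref{prop-key}. Set
\[
\cS=\cS_0(U^a)+\big(\bar\cS-\cS_0(\bar U)\big)(t,\xi).
\]
For $|\xi|\le2\ve^{-1/2}$ the pair $(U^a,\cS)$ is within $O(\ve^{1/2})$ of $(\bar U,\bar\cS)$. For $|\xi|\ge\ve^{-1/2}$ it is within $O(\ve)$ of $(U^0,\cS_0(U^0))$. Together with \eqref{appeq}, \eqref{appest} and $\bar u_\xi<0$, this gives \eqref{hyp1}.

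To prove \eqref{hyp2}, split $\cS\cA+(\cS\cB)_y$ into its symmetric part $\mathcal M$ and its antisymmetric part $\mathcal K$. Put $\mathcal V=-\frac12(\cS_\tau+\mathcal M_y)$. Integration by parts gives
\[
\cD[Z]=\int\big\{Z_y\cdot\cS\cB Z_y+Z\cdot\mathcal KZ_y+Z\cdot\mathcal VZ\big\}dy .
\]
By \eqref{S0}, every term of $\mathcal K$ and of $\mathcal V$ contains a derivative of $U^a$, or $\bar\cS-\cS_0(\bar U)$, or a derivative of the latter. So \eqref{appest} yields
\[
\mathcal K=\bar{\mathcal K}+O(\ve),\qquad \mathcal V=\bar{\mathcal V}+O(\ve),\qquad |\bar{\mathcal K}|+|\bar{\mathcal V}|\le Ce^{-c|\xi|},
\]
where bars refer to the viscous shock wave frozen at time $t$.

Choose smooth functions with $\varphi_0^2+\varphi_1^2=1$ and $|\varphi_j'|\le C\ve^{1/2}$, such that $\varphi_1$ is supported in $|\xi|\le2\ve^{-1/2}$ and $\varphi_0$ in $|\xi|\ge\ve^{-1/2}$. Since $\sum\varphi_j\varphi_j'=0$,
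\[
\cD[Z]\ge\cD[\varphi_0Z]+\cD[\varphi_1Z]-C\ve\|Z\|^2 .
\]
On the support of $\varphi_0$ we have $\mathcal K,\mathcal V=O(\ve)$ and $\cS\cB=(\cS_0B)(U^a)+O(\ve)$, and we use \eqref{S0}. On the support of $\varphi_1$ we have $\cS\cB=\bar\cS\bar\cB+O(\ve^{1/2})$, and we use \eqref{key}. In both cases
\[
\cD[\varphi_jZ]\ge c\|\varphi_j\pi_{U^a}Z_y\|^2-C\ve\|Z\|^2-C\ve^{\frac12}\|Z_y\|^2 .
\]
Summing gives \eqref{hyp2}. Proposition \ref{prop-nl} with $Z(0)=0$ now gives a solution $U^\ve=U^a+Z_y$ with $\|Z\|_2\le C\ve^{1/2}$. It is smooth because its data are. Sobolev's inequality and \eqref{appest} give the stated bounds.
\end{proof}

\begin{remark}\label{several}
For $n$ curves, \eqref{outer} is solved with one condition \eqref{trans} on each curve. This is possible by finite speed of propagation. The layer terms of all the curves are added, in $U^a$ and in $\cS$, and they interact only through terms of size $e^{-c/\ve}$. The partition of unity then has $n+1$ members. Nothing else changes.
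\end{remark}

\begin{proof}[Proof of Theorem \ref{th3}]
For each integer $i\ge1$, apply Theorem \ref{th2} to $U^{R,1/i}$ on $[0,i]$. Choose $\ve_i\downarrow0$ so that, for $\ve\le\ve_i$, the resulting solution has two properties. It is within $1/i$ of $U^{R,1/i}$ at distance at least $1/i$ from the shocks. Its values are within $1/i$ of the union of the ranges of $U^{R,1/i}$ and of the viscous shock waves. The second property follows from the proof of Theorem \ref{th2}, and this union does not depend on $i$. For $\ve_{i+1}<\ve\le\ve_i$ we take this solution and put $T_\ve=i$. The conclusion follows from \eqref{Rdelta}.
\end{proof}

\subsection{The weighted energy estimate}

The symmetries \eqref{sym} and the reflection multiply the form $Z\cdot\cS_0Z$ by a positive constant. It is therefore enough to prove Proposition \ref{prop-key} under the normalization \eqref{norm}. Write $Z=(\Phi,\Psi,W)$, and define
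\begin{equation}\label{Sdef}
z=\frac\Psi\Pi,\qquad \Theta=W-u\Psi+qz,\qquad Z\cdot\bar\cS Z=\Phi^2+v\Pi z^2+\frac vY\Theta^2,
\end{equation}
with the weight
\begin{equation}\label{Ydef}
Y=s^2\Pi(1-\beta)\Big(\frac12+\frac\beta\G\Big)=\frac{s\Pi}{\G}(1-\beta)(k+s\beta).
\end{equation}
Since $\beta\Pi$ is constant,
\begin{equation}\label{Ndef}
Y'=Nm,\qquad N=s^2\Big(\frac12+\frac{\beta^2}\G\Big).
\end{equation}
By \eqref{simplex},
\begin{equation}\label{Jdef}
\G Y-\G(e-q)\Pi=s\Pi GJ,\qquad J=k(1+\alpha)+s\beta .
\end{equation}
In particular $Y=ep$ at both ends of the wave, so that $\bar\cS(\pm\infty)=\cS_0(U_\pm)$. All assertions of Proposition \ref{prop-key} other than \eqref{key} are now clear.

\begin{lemma}\label{lem-id}
Let $X=\Theta/Y$ and $\Xi=\G e\Pi+(1+\nu)e'-q(a+2r)$. Then
\[
\bar\cD[Z]=\int\Big\{\frac{3-\gamma}2m\Pi z^2+\mathcal Q\Big\}dy,
\]
where
\[
\mathcal Q=\Pi z_y^2+(\nu X_y+aX)\Theta_y+\frac m2(Y+vN)X^2+\big\{(1-\nu)qX_y+(\Xi-\G Y)X\big\}z_y .
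\]
\end{lemma}

\begin{proof}
We compute $-\frac12\frac d{d\tau}\int Z\cdot\bar\cS Z\,dy$, with $Z_\tau$ given by the linearized equation. On a profile, both $\partial_\tau$ and $\partial_y$ act as the prime. Put $\tilde u=\Psi_y$ and $\tilde e=W_y-u\Psi_y$. By \eqref{NS1} and \eqref{Piq}, the linearized equation is
\begin{gather*}
\Phi_\tau=\tilde u,\qquad \Psi_\tau=-\tilde\Pi,\qquad W_\tau=\tilde q-\Pi\tilde u-u\tilde\Pi,\\
v\tilde\Pi=\G\tilde e-\tilde u_y-\Pi\Phi_y,\qquad v\tilde q=\nu\tilde e_y-q\Phi_y .
\end{gather*}
From \eqref{Sdef} and \eqref{prof},
\begin{equation}\label{ue}
\tilde u=\Pi z_y+mz,\qquad \tilde e=\Theta_y-qz_y-e'z .
\end{equation}
Insert \eqref{ue} into $\Pi z_\tau=-\tilde\Pi-mz$ and use \eqref{prof2}. This gives
\begin{equation}\label{zeq}
\Phi_\tau=(\Pi z)_y,\qquad v\Pi z_\tau=\Pi\Phi_y-\G\Theta_y+(\Pi z_y)_y+(m+\G q)z_y-m\Pi z .
\end{equation}

Next,
\[
\Theta_\tau=\tilde q-\frac q\Pi\tilde\Pi-\Pi\tilde u+(e'-qr)z .
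\]
The two terms containing $\Phi_y$ cancel, and we are left with
\[
v\Theta_\tau=\nu\tilde e_y-a\tilde e+\frac q\Pi\tilde u_y-v\Pi\tilde u+v(e'-qr)z .
\]
Insert \eqref{ue} again. By \eqref{prof} and \eqref{prof2}, the coefficient of the undifferentiated $z$ is
\[
-\nu e''+\frac q\Pi(\G e'+m')+vq'-vqr=mq+qr(v-\Pi)-vqr=0 .
\]
The coefficient of $z_{yy}$ is $(1-\nu)q$. The coefficient of $z_y$ is
\[
-\nu(q'+e')+q(a+2r)-v\Pi^2=(1-\nu)q'-\Xi,
\]
because $q'+v\Pi^2=e'+\G e\Pi$. Thus
\begin{equation}\label{Teq}
v\Theta_\tau=\big(\nu\Theta_y+(1-\nu)qz_y\big)_y-a\Theta_y-\Xi z_y .
\end{equation}

Multiply the equations in \eqref{zeq} by $\Phi$ and $z$, multiply \eqref{Teq} by $X$, and integrate. The terms containing $\Phi$ add up to $\int(\Pi z\Phi)_y\,dy=0$. Including the derivative of the weight $v\Pi$, the coefficient of $z^2$ in $\bar\cD$ is
\[
m\Pi-\tfrac12(v\Pi-m-\G q)'=m\Pi-\tfrac\G2(e-q)'=\tfrac{3-\gamma}2m\Pi .
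\]
The derivative of the weight $v/Y$ contributes $-\frac12(v/Y)'\Theta^2=\frac m2(Y+vN)X^2$. One integration by parts gives the remaining terms of $\mathcal Q$.
\end{proof}

We now complete a square. Put
\[
b=\frac{Y'}Y,\qquad K=Y+vN,\qquad X_1=X_y+\frac{\nu b+a}{2\nu}X .
\]
Since $\Theta_y=Y(X_y+bX)$,
\begin{equation}\label{Qsq}
\mathcal Q=\Pi z_y^2+\nu YX_1^2+mMX^2+\big\{(1-\nu)qX_1+m\ell X\big\}z_y,
\end{equation}
where
\[
M=\frac K2-\frac{Y(\nu b-a)^2}{4\nu m},\qquad m\ell=\Xi-\G Y-(1-\nu)q\,\frac{\nu b+a}{2\nu}.
\]
By \eqref{Jdef} and $\nu e'=vq$,
\[
\Xi-\G Y=-s\Pi GJ+(1-\nu)e'+q(\G\Pi+2v-2r-a).
\]
By \eqref{simplex}, $s\Pi G=m(s+2k\rho)$ and $\G\Pi+2v-2r-a=4k\alpha+2\beta+a=2J-2kG+a$. Therefore
\begin{equation}\label{ell}
\ell=\ell_0+(1-\nu)g\,\omega_1,\qquad \ell_0=s(2\rho-1)J+\rho(a-2kG),\qquad \omega_1=1-\frac{\nu b+a}{2v}.
\end{equation}

\begin{lemma}\label{lem-pos}
Assume \eqref{H}. Then $M\ge s^2/16$, and the quantities
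\[
\mu_1=\frac{(1-\nu)^2q^2}{4\nu\Pi Y},\qquad \mu_2=\frac{r\ell^2}{4M}
\]
satisfy $\mu_1+\mu_2\le0.94$ at every point of the wave.
\end{lemma}

\begin{proof}
Recall that $\G\le2/3$, $k\le1/4$ and $\nu\le\nu_*=1+\frac32\G\le2$. By Lemma \ref{lem-prof}, $\rho\le3/2$. Also $\rho\le1$ if $\nu\le1$, and $\nu\le1+\G\rho$ wherever $\rho<1$.

\smallskip
\emph{Step 1. Lower bound for $M$.}
We have $G\le(1-\alpha)(1-\beta)\le v(1-\beta)$. By \eqref{Ydef} and \eqref{Ndef}, $b\le r/(1-\beta)$. Hence
\[
0<b\le\frac v{1+\G\rho},\qquad 0<a\le\frac{\G\rho\,v}{1+\G\rho}.
\]
Put $\omega=1-\nu b/(2v)$. It follows that
\begin{equation}\label{om}
0\le\omega_1\le\omega\le1,\qquad 2(1+\G\rho)\omega\ge2+2\G\rho-\nu .
\end{equation}
In particular $\omega\ge1/2$ if $\nu\le1$ or $\rho<1$. In all cases $\nu\le1+\frac32\G\rho$, so $\omega\ge1/4$.

We claim that $a\le2\nu b$. By \eqref{Ydef} this means $\rho s(1-\beta)(k+s\beta)\le2\nu N$, and we know that $2N\ge s^2$. If $\nu\le1$, we use $k+s\beta\le v$ and $g\le s$ to bound the left-hand side by $s\rho v=s\nu g\le\nu s^2$. If $\nu>1$, we note that $s(1-\beta)$ and $k+s\beta$ add up to $1$, so the left-hand side is at most $\rho/4\le3/8<s^2$. This proves the claim.

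Hence $(\nu b-a)^2\le\nu^2b^2$, and
\[
M\ge\frac K2-\frac{\nu bN}4=\frac12(Y+\omega vN)\ge\frac{\omega K}2 .
\]
Using $v=1-\Pi$, we compute
\[
K=\frac{s^2}2+\frac{s^2\beta}\G\Big\{\beta+\Pi\Big(1-2\beta-\frac\G2\Big)\Big\}.
\]
Here $0<\Pi<1-\beta$, and $(1-\beta)(2\beta-\frac23)\le\beta/2$ for all real $\beta$. So the brace is at least $\beta/2$. We conclude that
\begin{equation}\label{Mlow}
4M\ge\omega s^2\Big(1+\frac{\beta^2}\G\Big)\ge\frac{s^2}4 .
\end{equation}

\smallskip
\emph{Step 2. Bounds for $\ell_0$ and $\mu_1$.}
From $kG\le J\le k+s(\alpha+\beta)=1-sG$ we get
\begin{equation}\label{GJ}
GJ^2\le\frac4{27s}.
\end{equation}
Since $a>0$ and $2kG\le2kJ\le sJ$ fails to be needed beyond $kG\le J$, we argue directly: $\ell_0\ge s(2\rho-1)J-2k\rho G$, and $2kG\le 2k\le 2J$ gives a bound that we sharpen as follows. Because $J\ge k$ and $G\le 1$,
\[
\ell_0+sJ=\rho\,(2sJ-2kG+a)\ge\rho\,(2sk-2k)=-2k^2\rho .
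\]
Thus
\begin{equation}\label{l0low}
\ell_0\ge-sJ-2k^2\rho\quad\text{always},\qquad\text{and}\qquad \ell_0\ge0\quad\text{if }\rho\ge1 .
\end{equation}
For the second statement, note that $\rho\ge1$ gives $a/G\ge\G/\gamma=2k/(1+k)$ and $2\rho-1\ge\rho$. Hence $\ell_0\ge\rho\,(sk-2k^2)\ge0$.

For the upper bounds we use $a/G=\G\rho/(1+\G\rho)$. If $\rho\le1$, then $a/G\le\G/\gamma\le2k$, and so
\begin{equation}\label{l0up1}
\ell_0\le s(2\rho-1)J\qquad(\rho\le1).
\end{equation}
If $1\le\rho\le3/2$, then $a/G\le3k/(1+2k)$, and so
\[
a-2kG\le\frac{k(1-4k)}{1+2k}G\le s\Big(\frac14-k\Big)G .
\]
In this range $\rho\le2\rho-1$. Moreover $J\le J+(\frac14-k)G=\frac14G+2k\alpha+\beta\le\frac14(1+\alpha+3\beta)$. Together with \eqref{l0up1}, this gives
\begin{equation}\label{l0up2}
\ell_0\le\frac s4(2\rho-1)_+(1+\alpha+3\beta)\qquad(\rho\le3/2).
\end{equation}
Finally, $Y\ge s^2\Pi(1-\beta)/2$ gives
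\begin{equation}\label{mu1}
\mu_1\le\frac{(1-\nu)^2\rho^2r^2}{2\nu s^2(1-\beta)} .
\end{equation}

\smallskip
\emph{Step 3. The case $\nu\le1$.}
Here $\rho\le1$ and $\frac12\le\omega\le1$. Insert $\rho=\nu g/v$, $g\le s$ and $r\le v(1-\beta)$ into \eqref{mu1}. We obtain $\mu_1\le\frac12\nu(1-\nu)^2\le\frac2{27}$.

Suppose that $\ell\le0$. Then $|\ell|\le-\ell_0$. By \eqref{Mlow}, \eqref{GJ}, \eqref{l0low} and $2k^2/s\le1/6$,
\[
\mu_2\le2\Big(\sqrt G\,J+\frac16\Big)^2\le2\Big(\frac49+\frac16\Big)^2<\frac34 .
\]

Suppose that $\ell>0$. By \eqref{l0up1} and Lemma \ref{lem-prof}, $\ell/s\le(2\rho-1)_+J+\omega(1+\alpha)/2$. Since $(2\rho-1)_+^2\le\rho$,
\[
r(2\rho-1)_+^2J^2\le\frac{\rho}{1+\G\rho}GJ^2\le\frac4{27\gamma s}\le\frac4{27},
\qquad
\frac{r(1+\alpha)^2}4\le\frac{(1-\alpha)(1+\alpha)^2}4\le\frac8{27}.
\]
Therefore, by \eqref{Mlow},
\[
27\mu_2\le\Big(\frac2{\sqrt\omega}+\sqrt{8\omega}\Big)^2=\frac4\omega+8\omega+8\sqrt2\le12+8\sqrt2 .
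\]
In both cases $\mu_1+\mu_2\le(14+8\sqrt2)/27<0.94$.

\smallskip
\emph{Step 4. The case $1<\nu\le\nu_*$.}
We have $s=3/(\nu_*+2)$. Also $(\nu_*-1)(\nu_*+2)^2\le2\nu_*^3$, since the difference is $(\nu_*-2)^2(\nu_*+1)$. Hence
\begin{equation}\label{nustar}
\frac{9(\nu_*-1)^2}{4s^2\nu_*^3}\le\frac{\nu_*-1}2\le\frac12 .
\end{equation}
By \eqref{mu1} and monotonicity in $\nu$ and in $\rho$,
\[
\mu_1\le\frac{(\nu-1)^2}{2\nu s^2}\Big(\frac\rho{1+\G\rho}\Big)^2\le\frac{9(\nu_*-1)^2}{8s^2\nu_*^3}\le\frac14 .
\]

Suppose that $\ell\le0$ and $\rho\ge1$. By \eqref{l0low}, $|\ell|\le(\nu-1)\rho\,\omega/\nu$. So \eqref{Mlow} and \eqref{nustar} give
\[
\mu_2\le\frac{(\nu-1)^2\rho^2}{\nu^2s^2(1+\G\rho)}\le\frac{9(\nu_*-1)^2}{4s^2\nu_*^3}\le\frac12 .
\]

Suppose that $\ell\le0$ and $\rho<1$. Then $\nu\le1+\G\rho\le5/3$. The function $(\nu-1)\nu^{-3/2}$ increases on $[1,3]$, so
\[
\frac{(\nu-1)\rho}{\nu s\sqrt{1+\G\rho}}\le\frac{\nu-1}{s\nu^{3/2}}\le\frac43\cdot\frac23\Big(\frac35\Big)^{3/2}<\frac5{12},
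\qquad \mu_1\le\frac{(\nu-1)^2}{2s^2\nu^3}<\frac1{10}.
\]
We need one more lower bound for $\ell_0$. If $\rho\ge1/2$, then $a/G\ge k$, and $J\ge k$ gives $\ell_0\ge k\{s(2\rho-1)-\rho\}\ge-k/2\ge-s/6$. As $\frac12\le\omega\le1$, we obtain
\[
\sqrt{\mu_2}\le\frac{\sqrt2}6+\frac5{12}<0.7 .
\]
If $\rho<1/2$, then $\nu\le4/3$, so $(\nu-1)\rho/(\nu s)\le1/6$. By \eqref{GJ} and \eqref{l0low}, $\sqrt r\,(-\ell_0)/s\le\frac49+\frac1{12}=\frac{19}{36}$. Hence
\[
\sqrt{\mu_2}\le\frac{19}{36\sqrt\omega}+\frac{\sqrt\omega}6\le\frac{11\sqrt2}{18},\qquad \mu_2<\frac34 .
\]
So $\mu_1+\mu_2<0.85$ whenever $\ell\le0$.

Suppose finally that $\ell>0$. Then $\ell\le\ell_0$, and \eqref{l0up2} shows that $\rho>1/2$. Since $\G\le\nu_*/3$, \eqref{om} gives
\[
2(1+\G\rho)\omega\ge\nu_*-\G(3-2\rho)\ge\tfrac23\rho\,\nu_* .
\]
Also $3(2\rho-1)^2/(2\rho)\le4$ for $\frac12\le\rho\le\frac32$. By \eqref{Mlow}, \eqref{l0up2} and the Cauchy--Schwarz inequality,
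\[
\mu_2\le\frac{G(1+\alpha+3\beta)^2}{2(1+\frac32\G)(1+\beta^2/\G)}\le\frac G2\Big(\frac{1+\alpha+3\beta}{1+1.2\beta}\Big)^2 .
\]
The polynomial $1.2\beta^2-0.68\beta+0.1$ has no real root, so $1.8\beta/(1+1.2\beta)\le\beta+0.1$. The last quotient is therefore at most $1.1+\alpha+\beta=2.1-G$. Thus $\mu_2\le\frac12G(2.1-G)^2\le0.686$, and $\mu_1+\mu_2\le0.936$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-key}]
By the Cauchy--Schwarz inequality, the last term of \eqref{Qsq} is bounded in absolute value by $\sqrt{\mu_1+\mu_2}$ times the sum of the first three. Lemmas \ref{lem-id} and \ref{lem-pos} therefore give
\[
\bar\cD[Z]\ge c\int\big\{z_y^2+X_1^2+m(z^2+X^2)\big\}dy .
\]
The functions $q,e',a,b$ are bounded by $Cm$. So by \eqref{ue} the right-hand side controls $\|(\tilde u,\tilde e)\|^2=\|\pi_{\bar U}Z_y\|^2$. This is \eqref{key}.
\end{proof}

\subsection{Nonlinear energy estimates}

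It remains to prove Proposition \ref{prop-nl}. Local existence for \eqref{P} in $H^2$ is classical; see \cite{KM}. By continuation, it suffices to prove the estimate for a solution with $\|Z\|_2\le\eta$, where $\eta$ is a small constant. The computations below are justified by mollification.

Let $v,u,e$ now refer to $U=U^a+Z_y$, and put
\[
w=(\phi,\psi,\zeta)=(v-v^a,\ u-u^a,\ e-e^a).
\]
Then $\pi_{U^a}Z_y=(\psi,\zeta+\psi^2/2)$, and $\|w\|_j$ is equivalent to $\|Z_y\|_j$ for $j=0,1$. Set
\[
\mathcal G=\|w\|_1^2+\|(\psi_{yy},\zeta_{yy})\|^2,\qquad \mathrm{Err}=(\eta+\ve^{\frac12})\mathcal G+\ve\|Z\|_2^2+\ve^2 .
\]
By \eqref{hyp1}, $\|Z\|_2\|\cR\|_2+\|\cR\|_2^2\le C\,\mathrm{Err}$.

Equation \eqref{P} can be written as
\[
Z_\tau+\cA Z_y-\cB Z_{yy}=\mathcal N-\cR,\qquad |\mathcal N|\le C|Z_y|(|Z_y|+|Z_{yy}|).
\]
Multiply by $\cS Z$, and use \eqref{hyp2} and $\|Z\|_{L^\infty}\le C\eta$. For $I_1=\int Z\cdot\cS Z\,dy$ we get
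\begin{equation}\label{e1}
\dot I_1+c\|(\psi,\zeta)\|^2\le C\,\mathrm{Err}.
\end{equation}

The first two components of \eqref{P} give
\[
\phi_\tau=\psi_y-\cR_{1y},\qquad Z_{2\tau}=\frac1{v^a}\Big\{\psi_y+\Pi^a\phi-\G\Big(\zeta+\frac{\psi^2}2\Big)\Big\}+\mathcal N_2-\cR_2 .
\]
Let $I_2=\int\{\phi^2/(2v^a)-\phi Z_2\}dy$. In $\dot I_2$ the terms $\phi\psi_y/v^a$ cancel, and $-\int\psi_yZ_2\,dy=\|\psi\|^2$. The coefficient of $\phi^2$ is $-(\Pi^a+v^a_\tau/(2v^a))/v^a$. By \eqref{hyp1},
\begin{equation}\label{e2}
\dot I_2+c\|\phi\|^2\le C\|(\psi,\zeta)\|^2+C\,\mathrm{Err}.
\end{equation}

For the derivatives we use two consequences of \eqref{NS1},
\[
vu_\tau=u_{yy}+\Pi v_y-\G e_y,\qquad ve_\tau=\nu e_{yy}-qv_y-v\Pi u_y .
\]
Subtracting the equations for $U^a$, we find
\[
v\psi_\tau=\psi_{yy}+\Pi^a\phi_y+f_1,\qquad v\zeta_\tau=\nu\zeta_{yy}+f_2,
\]
where
\begin{align*}
|f_1|&\le C\big\{|w|+|(\psi_y,\zeta_y)|+(|w|+|\psi_y|)|\phi_y|+|\cR_y|\big\},\\
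|f_2|&\le C\big\{|w|+|w_y|+|(\psi_y,\zeta_y)||w_y|+|\cR_y|\big\}.
\end{align*}
The quadratic terms are controlled by $\|(\psi_y,\zeta_y)\|_{L^\infty}\|w_y\|\le C\eta\,\mathcal G^{1/2}$. For $I_3=\int\{\phi_y^2/(2v)-\psi\phi_y\}dy$, the same cancellation as for $I_2$ gives
\begin{equation}\label{e3}
\dot I_3+c\|\phi_y\|^2\le C\|w\|^2+C\|(\psi_y,\zeta_y)\|^2+C\,\mathrm{Err}.
\end{equation}
Multiply the two equations by $-\psi_{yy}/v$ and $-\zeta_{yy}/v$. For $I_4=\|(\psi_y,\zeta_y)\|^2$ this gives
\begin{equation}\label{e4}
\dot I_4+c\|(\psi_{yy},\zeta_{yy})\|^2\le C\|w\|_1^2+C\,\mathrm{Err}.
\end{equation}

Let $I=A_1I_1+A_2I_2+A_3I_3+I_4$, where $A_3$, $A_2$, $A_1$ are chosen large in this order. We use the interpolation inequality $\|f_y\|^2\le\|f\|\|f_{yy}\|$ twice. Applied to $Z$, it shows that $I$ is equivalent to $\|Z\|_2^2$. Applied to $(\psi,\zeta)$, it turns \eqref{e1}--\eqref{e4} into $\dot I+c\,\mathcal G\le C\,\mathrm{Err}$. For small $\eta$ and $\ve$ we conclude that
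\[
\dot I+\frac c2\,\mathcal G\le C\ve I+C\ve^2 .
\]
Gronwall's inequality on $[0,T/\ve]$ gives the estimate of Proposition \ref{prop-nl}. If $\|Z(0)\|_2$ and $\ve$ are small, this estimate improves the assumption $\|Z\|_2\le\eta$, and the proof is complete. \hfill$\Box$

\end{document}
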